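\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bS}{\boldsymbol{S}}
\newcommand{\bU}{\boldsymbol{U}}
\newcommand{\bR}{\boldsymbol{R}}
\newcommand{\bY}{\boldsymbol{Y}}
\newcommand{\bW}{\boldsymbol{W}}
\newcommand{\bZ}{\boldsymbol{Z}}
\newcommand{\dW}{d_{\mathrm{W}_q}}
\newcommand{\dc}{d_{\mathrm{c}}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Berry--Esseen and Wasserstein bounds of order $(\log\log T)^{-1/2}$\\ in Selberg's central limit theorem}
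\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove, without any unproved hypothesis, that Selberg's central limit theorem for $\log\zeta(\frac12+it)$ holds with error $O((\log\log T)^{-1/2})$. This removes the powers of $\log\log\log T$ from the error terms of Selberg and Tsang. The bound holds uniformly over convex sets and in every Wasserstein metric of finite order. It also holds for the joint distribution at any fixed finite set of shifts, and for two or more shifts we show that its order is optimal. As an application, we find the exact rate of normal approximation for the number of zeros in a random window of fixed length.
\end{abstract}

\noindent\textbf{Keywords:} Riemann zeta function; Selberg's central limit theorem; multivariate normal approximation; Berry--Esseen bound; Wasserstein distance

\noindent\textbf{AMS 2020 Subject Classification:} Primary 11M06; 60F05; Secondary 11M26

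\section{Introduction}

Selberg's central limit theorem is the basic result on the values of the Riemann zeta function on the critical line. It says that if $\tau$ is uniform on $[T,2T]$, then $\log\zeta(\frac12+i\tau)$, divided by $(\frac12\log\log T)^{1/2}$, converges in distribution to a standard normal vector in $\R^2$. The classical error terms are due to Selberg \cite{s46,s92} and Tsang \cite[Chapter 6]{tsang}. In the Kolmogorov metric they are
\begin{equation}\label{old}
O\bigg(\frac{(\log\log\log T)^2}{\sqrt{\log\log T}}\bigg)\quad\text{and}\quad O\bigg(\frac{\log\log\log T}{\sqrt{\log\log T}}\bigg)
\end{equation}
for the real and the imaginary part, respectively.

The theorem has since been extended and reproved several times. Fujii \cite{fujii} studied the number of zeros in short intervals, and Bourgade \cite{bourgade} found the joint limit law at several shifts. Radziwi\l\l\ and Soundararajan \cite{rs17} gave a short proof for the real part. Roberts \cite{roberts} made their proof quantitative and obtained the first rate in \eqref{old} in the bounded Wasserstein metric, also in a multivariate setting. To the best of our knowledge, it has remained open whether the triple logarithms in \eqref{old} can be removed.

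In this paper we remove them, for the joint distribution of the real and imaginary parts at any fixed number of shifts. Theorem \ref{thmW} gives the rate $(\log\log T)^{-1/2}$ in all Wasserstein metrics, and Theorem \ref{thmC} gives it uniformly over convex sets. Theorem \ref{thmL} shows that the rate is optimal as soon as there are two shifts.

The approach comes from the work of Anastasiou and Gaunt \cite{ag} on maximum likelihood estimators. They write a nonlinear statistic as a linear statistic plus a remainder, on one probability space. The triangle inequality then bounds the Wasserstein distance by a moment of the remainder plus the error in the central limit theorem of Bonis \cite{bonis}. Here the linear statistic is Selberg's sum over primes, and two new difficulties arise. First, the summands are only approximately independent. We deal with this by coupling them to independent summands, one range of primes at a time. Second, for indicator functions a moment bound on the remainder is not enough. As in the work of Chen and Shao \cite{cs}, the remainder must be controlled jointly with the event that the linear statistic is near the boundary of the set. We achieve this with a zero-density argument that remains valid under an arbitrary nonnegative polynomial weight.

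Several tools are borrowed. The division of the primes into ranges, with Taylor expansions of increasing length, follows Harper \cite{harper} and Radziwi\l\l\ and Soundararajan \cite{rs15}. Polynomial approximations to indicator functions were combined with twisted moments by Arguin, Bourgade and Radziwi\l\l\ \cite{abr}. The pointwise formula for $\log\zeta$ and the detection of zeros by a mollifier are adapted from Selberg \cite{s46}.

Section \ref{sec2} introduces the notation, the metrics and the results we quote. Section \ref{sec3} contains the main theorems and their proofs, and Section \ref{sec4} gives two applications. The weighted estimate for the remainder is proved in Appendix \ref{app}.

\section{Setting}\label{sec2}

\subsection{Notation and the random model}

Fix $d\ge1$, distinct real numbers $h_1,\dots,h_d$, and $q\ge2$. Implied constants may depend on these, and $T$ is assumed to be large. The letter $p$ denotes a prime, and $\rho=\beta+i\gamma$ is a nontrivial zero of $\zeta$, counted with multiplicity. When $t$ is not the ordinate of a zero, $\log\zeta(\sigma+it)$ is defined by continuous variation from $+\infty+it$. We identify $\mathbb{C}^d$ with $\R^{2d}$ and put
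\[
L=\log T,\qquad v=\sqrt{\tfrac12\log L},\qquad \bY=\big(\log\zeta(\tfrac12+i\tau+ih_k)\big)_{k\le d},\qquad \bW=\bY/v .
\]
The vector $\bZ$ is standard normal in $\R^{2d}$.

Let $f(p)$ be independent and uniform on the unit circle, and extend $f$ multiplicatively to the positive rationals. The deterministic counterpart of $f$ is $f_t(r)=r^{-it}$. A \emph{polynomial of length at most $N$} is a function $\Omega(f)=\sum_r\omega(r)f(r)$ on the infinite torus, where $r=a/b$ runs over reduced fractions with $ab\le N$. The length of a product is at most the product of the lengths. Since $|\omega(r)|\le\E|\Omega(f)|$,
\begin{equation}\label{sup}
\sup|\Omega|\le\sum_r|\omega(r)|\le N^2\,\E|\Omega(f)|.
\end{equation}
Also $|\log r|\ge1/N$ for $r\ne1$. Integrating term by term therefore gives
\begin{equation}\label{mv}
|\E\,\Omega(f_\tau)-\E\,\Omega(f)|\le 2T^{-1/2}\,\E|\Omega(f)|\qquad\text{if }N\le T^{1/10}.
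\end{equation}
The same holds if $\tau$ is uniform on any other interval of length $T$. We put $\theta=1/100$ and call a polynomial \emph{short} if its length is at most $T^\theta$.

For a large constant $j_0$ and $j_0\le j\le J:=\lfloor\frac12\log L\rfloor$, let
\[
y_j=\exp(Le^{-j}),\qquad x=y_{j_0}.
\]
Thus $\log x\asymp L$, $\log y_J\asymp L^{1/2}$ and $J\asymp v^2$. Let $\mathcal P_j$ be the set of primes in $(y_{j+1},y_j]$ if $j<J$, and let $\mathcal P_J$ be the set of primes up to $y_J$. Define
\[
\bU_j(f)=\sum_{p\in\mathcal P_j}\bigg(\frac{f(p)}{p^{1/2+ih_k}}+\frac{f(p)^2}{2p^{1+2ih_k}}\bigg)_{k\le d},\qquad
\bS(f)=\sum_{j=j_0}^J\bU_j(f),\qquad \bR=\bY-\bS(f_\tau).
\]
The vectors $\bU_j(f)$ are independent, and their coordinates have length at most $y_j^2$. We have $\sum_{p\in\mathcal P_j}1/p\ll j$, so Hoeffding's inequality gives
\begin{equation}\label{subg}
\|\bU_j(f)\|_m\le C_d\sqrt{mj},\qquad m\ge1.
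\end{equation}

Let $k_j$ be the least even integer that is at least $e^{j/2}$. For $U\in\R^{2d}$ put $r_j(U)=(j^2|U|)^{k_j}/k_j!$. Fix an even integer $A\ge2q$. We choose $j_0$, depending only on $d$ and $A$, so large that
\begin{equation}\label{j0}
x^{36A}\le T^\theta,\qquad 2\sum_{j\ge j_0}(2k_j+4)e^{-j}\le\theta,\qquad \|r_j(\bU_j(f))\|_8\le e^{-k_j}\quad(j_0\le j\le J).
\end{equation}
The last condition can be met because \eqref{subg} bounds the norm by $(C_d'\,j^{5/2}k_j^{-1/2})^{k_j}$. By the second condition, any polynomial expression of degree at most $2k_j+4$ in each $\bU_j$ is short.

\subsection{Probability metrics}

For random vectors $\boldsymbol X$ and $\boldsymbol X'$ in $\R^m$, the Wasserstein distance $\dW(\boldsymbol X,\boldsymbol X')$ is the minimum of $\|\boldsymbol X-\boldsymbol X'\|_q$ over all couplings. It is defined for every order $q\ge1$ and is nondecreasing in $q$, so nothing is lost by assuming $q\ge2$ in upper bounds. The convex distance is
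\[
\dc(\boldsymbol X,\boldsymbol X')=\sup_C|\PP(\boldsymbol X\in C)-\PP(\boldsymbol X'\in C)|,
\]
where $C$ runs over the convex Borel sets. It dominates the Kolmogorov distance between $\boldsymbol X$ and $\boldsymbol X'$, and also that between any linear functional of the two vectors.

\subsection{Known bounds}

We use two normal approximation theorems for independent summands. In both, $\boldsymbol G$ is standard normal in $\R^m$.

\begin{theorem}[Bonis \cite{bonis}]\label{bonis}
Let $q\ge2$, and let $\xi_1,\xi_2,\dots$ be i.i.d.\ centred vectors in $\R^m$ with identity covariance and $\E|\xi_1|^{q+2}<\infty$. Then $\dW(\xi_1+\dots+\xi_n,\sqrt n\,\boldsymbol G)$ is bounded uniformly in $n\ge1$.
\end{theorem}

\begin{theorem}[Bentkus \cite{bentkus}]\label{bentkus}
Let $\xi_1,\dots,\xi_n$ be independent centred vectors in $\R^m$ whose sum has invertible covariance $\Sigma$. Then $\dc(\sum_i\xi_i,\Sigma^{1/2}\boldsymbol G)\ll m^{1/4}\sum_i\E|\Sigma^{-1/2}\xi_i|^3$.
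\end{theorem}

We also need the bound $\PP(\dist(\boldsymbol G,\partial C)\le\epsilon)\ll_m\epsilon$, which is uniform over convex sets $C$ \cite[Section 3]{brr}. Apart from textbook facts, the only input about $\zeta$ is the twisted second moment. We quote it with a weakened error term.

\begin{theorem}[Selberg \cite{s46}; see {\cite[Lemma 4]{rs17}}]\label{twisted}
Uniformly for coprime $a,b$ with $ab\le T$ and for $\frac12+\frac1L\le\sigma\le\frac45$,
\[
\E\big[|\zeta(\sigma+i\tau)|^2f_\tau(a/b)\big]=\frac{\zeta(2\sigma)}{(ab)^{\sigma}}+\frac{\zeta(2-2\sigma)}{(ab)^{1-\sigma}}\,\E\Big[\Big(\frac{\tau}{2\pi}\Big)^{1-2\sigma}\Big]+O(ab\,T^{-1/3}).
\]
\end{theorem}

\section{Main results and proofs}\label{sec3}

\begin{theorem}\label{thmW}
For every fixed $q\in[1,\infty)$, we have $\dW(\bW,\bZ)\ll(\log\log T)^{-1/2}$.
\end{theorem}

\begin{theorem}\label{thmC}
We have $\dc(\bW,\bZ)\ll(\log\log T)^{-1/2}$.
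\end{theorem}

\begin{theorem}\label{thmL}
If $d\ge2$, then $d_{\mathrm W_1}(\bW,\bZ)$ and $\dc(\bW,\bZ)$ are both $\gg(\log\log T)^{-1/2}$. Hence the bounds of Theorems \ref{thmW} and \ref{thmC} have the exact order.
\end{theorem}

\begin{remark}
For $d=1$ we do not claim optimality. The random matrix model of Keating and Snaith \cite{ks} suggests that the distances are then of order $1/\log\log T$. By Theorem \ref{thmL}, no argument that applies equally to two shifts can give such a bound.
\end{remark}

\begin{remark}
Theorem \ref{thmC} is not a consequence of Theorem \ref{thmW}. A Wasserstein bound of order $q$ and size $\epsilon$ gives only $\dc\ll\epsilon^{q/(q+1)}$, and letting $q$ grow with $T$ brings back powers of $\log(1/\epsilon)\asymp\log\log\log T$. The weight $\Omega$ in the next proposition is what avoids this loss.
\end{remark}

\begin{proposition}\label{prop}
For each $\lambda\in[1,L^2]$ there are nonnegative functions $X'_\lambda,X''_\lambda$ of $f$ such that
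\begin{equation}\label{dom}
\E\big[\Omega(f_\tau)\one\{|\bR|>\lambda\}\big]\le\E\big[\Omega(f)(X'_\lambda+X''_\lambda)\big]
\end{equation}
for every nonnegative short polynomial $\Omega$. The function $X'_\lambda$ depends only on the $f(p)$ with $p>y_J$, and
\[
\|X'_\lambda\|_2\ll\lambda^{-A},\qquad\|X''_\lambda\|_2\ll L^{-1/6}\lambda^{-A}.
\]
Moreover $\|\bR\|_q\ll1$.
\end{proposition}

The last assertion is classical \cite{s46,tsang}; the new part is \eqref{dom}. Both are proved in Appendix \ref{app}. We need two further lemmas. The first concerns the random model.

\begin{lemma}\label{model}
We have $\dW(\bS(f),v\bZ)\ll1$ and $\dc(\bS(f),v\bZ)\ll v^{-2}$. For all convex sets $C$ and all $\lambda\ge1$,
\begin{equation}\label{shell}
\PP\big(\dist(\bU_J(f),\partial C)\le\lambda\big)\ll\lambda/v.
\end{equation}
\end{lemma}

\begin{proof}
By the prime number theorem, $\sum_{p\le y}p^{-1-ih}$ is bounded in $y$ for fixed $h\ne0$. Hence $\bS(f)$ has covariance $v^2I+O(1)$, and $\bU_J(f)$ has covariance $\frac12v^2I+O(1)$. The third absolute moments of their summands have bounded sum. A change of $O(1)$ in these covariances changes the corresponding normal law by $O(v^{-2})$ in total variation. Theorem \ref{bentkus} now gives the convex distance bound. It also gives \eqref{shell}, because the shell is the difference of two nested convex sets and has normal probability $O(\lambda/v)$.

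For the Wasserstein bound, put $a(y)=(y^{-1/2-ih_k})_{k\le d}$. Let $B_n$ be the set of primes $p\le x$ in $[n^2,(n+1)^2)$, so that $|a(p)-a(n^2)|\ll1/p$ for $p\in B_n$. We use the Marcinkiewicz--Zygmund inequality $\|\sum\xi_i\|_q^2\ll\sum\|\xi_i\|_q^2$ for independent centred vectors. It shows that $\bS(f)$ is within $O(1)$ in $L^q$ of
\[
\sum_na(n^2)\sum_{p\in B_n}f(p).
\]
Let $G(p)$ be independent complex normal variables with the same covariance as $f(p)$. By Theorem \ref{bonis}, each inner sum can be coupled with $\sum_{p\in B_n}G(p)$ at distance $O(1)$ in $L^q$. Take these couplings independently over $n$. The differences are centred and $|a(n^2)|\ll1/n$, so the total cost is $O(1)$. Changing $a(n^2)$ back to $a(p)$ costs $O(1)$ again. We arrive at a centred normal vector with covariance $\Sigma=v^2I+O(1)$, and $\|(\Sigma^{1/2}-vI)\bZ\|_q\ll1/v$.
\end{proof}

The second lemma approximates the addition of a small independent noise to $\bU_j$ by a kernel that is polynomial in $\bU_j$. Fix a Schwartz function $g$ on $\R^{2d}$ with $\int|g|^2=1$, whose Fourier transform is supported in the unit ball. Put $g_j(u)=j^{2d}g(j^2u)$, and let $\xi_j$ be independent vectors with densities $|g_j|^2$, independent of $\tau$ and $f$. Then $\|\xi_j\|_m\ll_m j^{-2}$.

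\begin{lemma}\label{kernel}
For $j_0\le j\le J$ there are nonnegative functions $\kappa_j(u,U)$ and $\varepsilon_j(U)$ of $u,U\in\R^{2d}$, polynomial in $U$ of degree at most $2k_j+2$, such that
\begin{equation}\label{ker}
\int(1+|u-U|^2)\,\big|\kappa_j(u,U)-|g_j(u-U)|^2\big|\,du\le\varepsilon_j(U),\qquad\|\varepsilon_j(\bU_j(f))\|_2\ll e^{-j}.
\end{equation}
\end{lemma}

\begin{proof}
Write $k=k_j$ and $r=r_j(U)$. Let
\[
\kappa_j(u,U)=\Big|\sum_{n<k}\frac{(-U\cdot\nabla)^ng_j(u)}{n!}\Big|^2 .
\]
The sum differs from $g_j(u-U)$ by
\[
E(u)=\int_0^1\frac{(1-s)^{k-1}}{(k-1)!}\,(-U\cdot\nabla)^kg_j(u-sU)\,ds.
\]
The Fourier transform of $g_j$ is supported in the ball of radius $j^2$. By Plancherel's theorem, $(U\cdot\nabla)^kg_j$ has $L^2$ norm at most $(j^2|U|)^k$, and its product with $|u|$ has $L^2$ norm $O(k(j^2|U|)^k)$. Hence the $L^2$ norm of $(1+|u-U|)E(u)$ is $O((k+|U|)r)$. By the Cauchy--Schwarz inequality, the first bound in \eqref{ker} holds with
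\[
\varepsilon_j(U)=C(k^2+|U|^2)(r+r^2)
\]
for a suitable constant $C$. This is a polynomial in $U$ because $k$ is even. By \eqref{subg} and \eqref{j0}, $\|\varepsilon_j(\bU_j(f))\|_2\ll k^2e^{-k}\ll e^{-j}$.
\end{proof}

Put $m_j(U)=\int\kappa_j(u,U)\,du$. It follows from \eqref{ker} that $|m_j-1|\le\varepsilon_j$ and that
\begin{equation}\label{mass}
\prod_{i\in\mathcal I}\|m_i(\bU_i(f))\|_2\ll1,\qquad \E\int|u-\bU_j(f)|^2\kappa_j(u,\bU_j(f))\,du\ll j^{-4},
\end{equation}
uniformly over sets of indices $\mathcal I$.

\bigskip
\noindent\emph{Proof of Theorem \ref{thmW}.} By the triangle inequality,
\[
\dW(\bY,v\bZ)\le\|\bR\|_q+\dW(\bS(f_\tau),\bS(f))+\dW(\bS(f),v\bZ).
\]
The first and last terms are $O(1)$ by Proposition \ref{prop} and Lemma \ref{model}. Put $a_j=\bU_j(f_\tau)+\xi_j$ and $b_j=\bU_j(f)+\xi_j$. Since $\sum_j\|\xi_j\|_q\ll1$, it suffices to show that $\dW(\sum a_j,\sum b_j)\ll1$.

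The density of $(a_i)_{i\ge j}$ is $\E\prod_{i\ge j}|g_i(u_i-\bU_i(f_\tau))|^2$. Replace the factors by $\kappa_i(u_i,\bU_i(f_\tau))$ one at a time, starting from $i=J$. By \eqref{ker}, \eqref{mv} and \eqref{mass}, the total change in $L^1$ norm is at most
\[
\sum_{i\ge j}\E\Big[\varepsilon_i(\bU_i(f_\tau))\prod_{n>i}m_n(\bU_n(f_\tau))\Big]\ll e^{-j}.
\]
The same holds for $(b_i)_{i\ge j}$ with $f$ in place of $f_\tau$. After the replacement, the two functions differ by $O(T^{-1/2})$ in $L^1$, by \eqref{mv}. So the total variation distance $\eta_j$ between $(a_i)_{i\ge j}$ and $(b_i)_{i\ge j}$ is $O(e^{-j})$.

Now generate both sequences in the order $j=J,J-1,\dots,j_0$. As long as they agree, use a maximal coupling of the conditional laws of the next terms. Afterwards continue independently. The first disagreement occurs at $j$ with probability at most the mean, under the law of $(a_i)_{i>j}$, of the total variation distance between these conditional laws. This mean is at most $\eta_j+\eta_{j+1}$, where $\eta_{J+1}=0$. Hence $\PP(a_j\ne b_j)\ll e^{-j}$.

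By \eqref{subg}, and by \eqref{mv} applied to $|\bU_j|^A$, we have $\|a_j\|_{2q}+\|b_j\|_{2q}\ll\sqrt j$. H\"older's inequality gives
\[
\Big\|\sum_ja_j-\sum_jb_j\Big\|_q\ll\sum_j\sqrt j\,e^{-j/(2q)}\ll1 .
\]
Thus $\dW(\bY,v\bZ)\ll1$, and we divide by $v$. \hfill$\Box$

\bigskip
\noindent\emph{Proof of Theorem \ref{thmC}.} By Lemma \ref{model}, it suffices to prove that
\begin{equation}\label{goal}
\PP(\bY\in C)-\PP(\bS(f)\in C)\ll1/v
\end{equation}
for every convex set $C$. We carry out one computation in two cases:
\[
(f^*,\bY^*,\bR^*)=(f_\tau,\bY,\bR)\qquad\text{and}\qquad(f^*,\bY^*,\bR^*)=(f,\bS(f),0).
\]
In both cases we write $\bU_i$ for $\bU_i(f^*)$, so that $\bY^*=\sum_i\bU_i+\bR^*$.

For $j_0-1\le j\le J$ and $u=(u_{j+1},\dots,u_J)$, put
\[
\Pi_j(u)=\prod_{i>j}\kappa_i(u_i,\bU_i),\qquad\bar u=\sum_{i>j}u_i .
\]
For $j\ge j_0$ put $c_j=1-m_j(\bU_j)$, and abbreviate $\varepsilon_j(\bU_j)$ to $\varepsilon_j$. Put $c_{j_0-1}=\varepsilon_{j_0-1}=1$. Then $|c_j|\le\varepsilon_j$. Since $\int\Pi_j\,du=\prod_{i>j}m_i(\bU_i)$, telescoping gives $\sum_jc_j\int\Pi_j\,du=1$. Therefore
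\begin{equation}\label{tel}
\PP(\bY^*\in C)=\sum_{j=j_0-1}^J\E\int c_j\,\Pi_j(u)\,\one\{\bY^*\in C\}\,du .
\end{equation}
The term $j=J$ is at most $\E\varepsilon_J\ll L^{-1/2}$ in absolute value. In the other terms we replace $\bY^*$ by $\bar u$. Each term then becomes the expectation of a short polynomial in $f^*$. By \eqref{mv}, the resulting sums in the two cases differ by $O(T^{-1/2})$.

Let $\psi(y)=\min(\dist(y,\partial C),L)$. The replacement changes the indicator only if $\psi(\bar u)\le|\bY^*-\bar u|$. So \eqref{goal} will follow, on summing over $j<J$, once we show in both cases that
\begin{equation}\label{Ej}
\mathcal E_j:=\E\int\varepsilon_j\,\Pi_j(u)\,\one\{\psi(\bar u)\le|\bY^*-\bar u|\}\,du\ll\frac{j^4e^{-j}}{v}.
\end{equation}

Write $\bY^*-\bar u=\bR^*+V$, where $V=\sum_iV_i$ with $V_i=\bU_i$ for $i\le j$ and $V_i=\bU_i-u_i$ for $i>j$. If $\psi(\bar u)>2$, there is a power of two $\lambda\in[1,L]$ with $2\lambda<\psi(\bar u)\le4\lambda$. Hence the indicator in \eqref{Ej} is at most
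\[
\one\{\psi(\bar u)\le4\}+\sum_\lambda\one\{\psi(\bar u)\le4\lambda\}\big(\one\{|\bR^*|>\lambda\}+\lambda^{-2}|V|^2\big),
\]
where $\lambda$ runs over the powers of two in $[1,L]$. Define nonnegative short polynomials in $f^*$ by
\[
\Omega_\lambda=\int\varepsilon_j\Pi_j\,\one\{\psi(\bar u)\le4\lambda\}\,du,\qquad
\widetilde\Omega_\lambda=\sum_ii^{3/2}\int\varepsilon_j\Pi_j\,\one\{\psi(\bar u)\le4\lambda\}\,|V_i|^2\,du .
\]
By the Cauchy--Schwarz inequality, $|V|^2\ll\sum_ii^{3/2}|V_i|^2$. Using \eqref{mv} and \eqref{dom}, we obtain in both cases
\begin{equation}\label{red}
\mathcal E_j\ll\E\,\Omega_1(f)+\sum_\lambda\Big(\E[\Omega_\lambda(f)(X'_\lambda+X''_\lambda)]+\lambda^{-2}\,\E\,\widetilde\Omega_\lambda(f)\Big).
\end{equation}

All expectations are now in the random model, where the $\bU_i$ are independent. By \eqref{ker}, the function $u_J\mapsto\E\kappa_J(u_J,\bU_J)$ is within $O(L^{-1/2})$ in $L^1$ of the density of $\bU_J+\xi_J$. Applying \eqref{shell} to translates of $C$ gives
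\begin{equation}\label{loc}
\sup_y\ \E\int\kappa_J(u_J,\bU_J)\,\one\{\psi(u_J+y)\le4\lambda\}\,du_J\ll\lambda/v .
\end{equation}
(When $4\lambda\ge L$ this is trivial.) We apply \eqref{loc} conditionally on the $f(p)$ with $p>y_J$, with the other $u_i$ fixed. Together with \eqref{ker} and \eqref{mass}, it gives
\[
\E\,\Omega_1\ll\frac{e^{-j}}v,\qquad
\E[\Omega_\lambda X'_\lambda]\ll\frac\lambda v\,\Big\|\varepsilon_j\prod_{j<i<J}m_i(\bU_i)\Big\|_2\|X'_\lambda\|_2\ll\frac{e^{-j}\lambda^{1-A}}{v}.
\]
For $X_\lambda''$ we drop the indicator and get $\E[\Omega_\lambda X''_\lambda]\ll e^{-j}L^{-1/6}\lambda^{-A}$.

It remains to bound the expectations of the integrals in $\widetilde\Omega_\lambda$. For $i\le j$ they are $O(je^{-j}\lambda/v)$, by \eqref{loc} and \eqref{subg}. For $j<i<J$ they are $O(i^{-4}e^{-j}\lambda/v)$, by \eqref{loc} and \eqref{mass}. For $i=J$ we drop the indicator and get $O(J^{-4}e^{-j})$. Since $J\asymp v^2$, it follows that
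\[
\E\,\widetilde\Omega_\lambda\ll j^4e^{-j}\lambda/v.
\]
Substituting these bounds into \eqref{red} and summing over $\lambda$ proves \eqref{Ej}. \hfill$\Box$

\bigskip
\noindent\emph{Proof of Theorem \ref{thmL}.} Let $\vartheta$ be the Riemann--Siegel theta function. The product $e^{i\vartheta(t)}\zeta(\frac12+it)$ is real, and $\vartheta'(t)=\frac12\log(t/2\pi)+O(1/t)$. Put $h=h_2-h_1$ and $\Theta=\Im Y_2-\Im Y_1$, where $Y_k$ is the $k$th complex coordinate of $\bY$. Then
\[
e^{2i\Theta}=e^{-2i(\vartheta(\tau+h_2)-\vartheta(\tau+h_1))}=(\tau/2\pi)^{-ih}+O(1/T),
\]
and so
\[
|\E e^{2i\Theta}|=\frac{|2^{1-ih}-1|}{|1-ih|}+O(1/T)\gg1 .
\]
The corresponding functional $\Theta'$ of $v\bZ$ has law $\mathrm N(0,2v^2)$, so $\E e^{2i\Theta'}\to0$. Since $y\mapsto e^{2iy}$ is Lipschitz, $d_{\mathrm W_1}(\bY,v\bZ)\gg1$.

For the convex distance, multiply $e^{2iy}$ by the piecewise linear cutoff that is $1$ on $[-Bv,Bv]$ and $0$ outside $[-2Bv,2Bv]$. Theorem \ref{thmW} gives $\E\Theta^2\ll v^2$, so the two expectations change by $O(B^{-2})$. The product has total variation $O(Bv)$. Integration by parts gives $1\ll B^{-2}+Bv\,\dc(\bW,\bZ)$, and we take $B$ to be a large constant. \hfill$\Box$

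\section{Examples}\label{sec4}

Let $\Phi$ denote the standard normal distribution function.

\subsection{The modulus and the argument}

Taking $d=1$ and half-planes in Theorem \ref{thmC} improves both bounds in \eqref{old}.

\begin{corollary}
Uniformly in $y\in\R$,
\[
\frac1T\operatorname{meas}\Big\{t\in[T,2T]:\ \log|\zeta(\tfrac12+it)|\le y\sqrt{\tfrac12\log\log T}\Big\}=\Phi(y)+O\Big(\frac1{\sqrt{\log\log T}}\Big).
\]
The same holds for $\arg\zeta(\frac12+it)=\Im\log\zeta(\frac12+it)$.
\end{corollary}

\begin{remark}
Let $I\subset[-v,v]$ be an interval. The corollary shows that $\PP(\log|\zeta(\frac12+i\tau)|\in I)$ is asymptotic to its normal approximation whenever $|I|\to\infty$, however slowly. It also shows that this probability is of exact order $|I|/v$ once $|I|$ exceeds an absolute constant. The bound \eqref{old} gives such conclusions only when $|I|$ is at least of order $(\log\log\log T)^2$.
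\end{remark}

\subsection{The number of zeros in a window}

Let $N(t)$ be the number of zeros with $0<\gamma\le t$.

\begin{corollary}
For fixed $h>0$,
\[
\sup_{y\in\R}\bigg|\PP\bigg(\frac{N(\tau+h)-N(\tau)-\frac{h}{2\pi}\log T}{\pi^{-1}\sqrt{\log\log T}}\le y\bigg)-\Phi(y)\bigg|\asymp\frac1{\sqrt{\log\log T}} .
\]
\end{corollary}

\begin{proof}
Take $h_1=0$ and $h_2=h$. We have $N(t)=1+\pi^{-1}\vartheta(t)+\pi^{-1}\Im\log\zeta(\frac12+it)$, so the numerator equals $\Theta/\pi+O(1)$, with $\Theta$ as in the proof of Theorem \ref{thmL}. The upper bound follows from Theorem \ref{thmC}. For the lower bound, note that the count is an integer. An open gap between consecutive integers next to $\frac h{2\pi}\log T$ therefore has probability zero, while its normal probability is $\gg1/v$.
\end{proof}

\appendix

\section{Further proofs and calculations}\label{app}

Put $\ell=\log x$. Fix a smooth function $\phi:\R\to[0,1]$ that equals $1$ on $(-\infty,\frac12]$ and $0$ on $[1,\infty)$. Define
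\[
R(t)=\log\zeta(\tfrac12+it)-\sum_{p\le x}\big(p^{-1/2-it}+\tfrac12p^{-1-2it}\big),
\]
so that $\bR=(R(\tau+h_k))_{k\le d}$.

\subsection{A pointwise bound for the remainder}

Let $K_0\le K\le L^{1/2}$, where $K_0\ge6$ is a large absolute constant, and put $\delta=K/\ell$. Call $t$ \emph{regular} if no zero satisfies both
\[
\beta-\tfrac12>\delta/2\qquad\text{and}\qquad|t-\gamma|\le x^{2(\beta-1/2)}/\ell .
\]
Let $\eta(t)$ be the distance from $t$ to the nearest ordinate of a zero. Define
\[
Q_1(f)=\frac1K\sum_{p\le x}\Big(1-p^{-\delta}\phi\Big(\frac{\log p}\ell\Big)\Big)\frac{f(p)}{\sqrt p},\qquad
Q_2(f)=\sum_{p\le x}\frac{\log p}{\ell}\,p^{-\delta}\phi\Big(\frac{\log p}\ell\Big)\frac{f(p)}{\sqrt p}.
\]
In both sums the coefficient of $f(p)/\sqrt p$ is $O(\log p/\ell)$. The following lemma is a variant of Selberg's approximate formula \cite{s46}.

\begin{lemma}\label{point}
Let $t\in[T/2,3T]$ be regular with $\eta(t)>0$, and put $B=K(1+|Q_1(f_t)|+|Q_2(f_t)|)$. Then
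\[
\#\{\rho:|\gamma-t|\le\delta\}\ll B,\qquad|R(t)|\ll B\big(1+\log^+(\delta/\eta(t))\big).
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be the von Mangoldt function, and put
\[
D(s)=\sum_n\frac{\Lambda(n)}{n^s}\phi\Big(\frac{\log n}\ell\Big),\qquad H(s)=\sum_{n\ge2}\frac{\Lambda(n)}{n^s\log n}\phi\Big(\frac{\log n}\ell\Big),\qquad \Psi(w)=-\int\phi'(y)e^{yw}\,dy .
\]
Then $\Psi(0)=1$ and $\Psi(w)\ll\max(e^{\Re w/2},e^{\Re w})(1+|w|)^{-2}$. Perron's formula gives
\[
D(s)=-\frac1{2\pi i}\int_{(2)}\frac{\zeta'}{\zeta}(s+w)\,\Psi(w\ell)\,\frac{dw}w .
\]
We move the contour to the left and bound the contributions of the pole of $\zeta$ and of its trivial zeros. For $s=\sigma+it$ with $\sigma\ge\frac12$, this yields
\begin{equation}\label{expl}
\frac{\zeta'}\zeta(s)+D(s)=-\sum_\rho\frac{\Psi((\rho-s)\ell)}{\rho-s}+O\big(x^{-(\sigma-1/2)/4}\big).
\end{equation}

For a zero $\rho$ write $b=\beta-\frac12$ and $u=t-\gamma$. By regularity and the symmetry $\rho\mapsto1-\bar\rho$, every zero satisfies
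\begin{equation}\label{alt}
|b|\le\delta/2\qquad\text{or}\qquad|u|>x^{2|b|}/\ell\ge2|b|>\delta .
\end{equation}
In particular $b^2\le(\delta^2+u^2)/4$. Put
\[
s_1=\tfrac12+\delta+it,\qquad\mathcal N=\sum_\rho\frac{\delta^2}{\delta^2+u^2}.
\]
Suppose that $\sigma\ge\frac12+\delta$. In the first case of \eqref{alt}, $\Re(\rho-s)\le-(\sigma-\frac12)/2$ and $|\rho-s|^2\gg\delta^2+u^2$. In the second case, $\Psi((\rho-s)\ell)\ll x^{|b|}x^{-(\sigma-1/2)/2}(\ell u)^{-2}$ and $x^{|b|}\le\ell|u|$. In both cases the term for $\rho$ in \eqref{expl} is $\ll x^{-(\sigma-1/2)/4}/(\ell(\delta^2+u^2))$. Hence, with an absolute implied constant,
\begin{equation}\label{right}
\frac{\zeta'}\zeta(s)+D(s)\ll x^{-(\sigma-1/2)/4}\Big(\frac{\mathcal N}{K\delta}+1\Big),\qquad\sigma\ge\tfrac12+\delta .
\end{equation}

On the other hand, use the Hadamard product and pair $\rho$ with $1-\bar\rho$. This gives
\[
\Re\frac{\zeta'}\zeta(s_1)+O(L)=\sum_\rho\Re\frac1{s_1-\rho}=\sum_\rho\frac{\delta(\delta^2-b^2+u^2)}{((\delta-b)^2+u^2)((\delta+b)^2+u^2)}\ge\frac{\mathcal N}{12\delta}.
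\]
Compare this with \eqref{right} at $s=s_1$. If $K_0$ is large enough, we obtain
\begin{equation}\label{count}
\mathcal N+\delta\Big|\frac{\zeta'}\zeta(s_1)\Big|\ll\delta|D(s_1)|+\delta L\ll B .
\end{equation}
Here we used $\delta D(s_1)=KQ_2(f_t)+O(K)$ and $\delta L\ll K$. The first assertion of the lemma follows.

Integrating \eqref{right} over $\sigma\ge\frac12+\delta$ gives $\log\zeta(s_1)=H(s_1)+O(B)$. Since $\sum_{p\le x}(\log p)/p\ll\ell$, we also have
\[
H(s_1)-\sum_{p\le x}\big(p^{-1/2-it}+\tfrac12p^{-1-2it}\big)=-KQ_1(f_t)+O(K)\ll B .
\]
Finally, the Hadamard product gives
\[
\log\zeta(s_1)-\log\zeta(\tfrac12+it)=\delta\frac{\zeta'}\zeta(s_1)+\sum_\rho\int_{1/2}^{1/2+\delta}\frac{s_1-s}{(s-\rho)(s_1-\rho)}\,d\sigma+O(1).
\]
We have $|s_1-\rho|\ge\frac12(\delta^2+u^2)^{1/2}$. The integral of $|s-\rho|^{-1}$ is at most $\delta/|u|$, and it is $O(1+\log(\delta/|u|))$ when $|u|<\delta$. So the sum over $\rho$ is $\ll\mathcal N(1+\log^+(\delta/\eta(t)))$. An application of \eqref{count} completes the proof.
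\end{proof}

\subsection{A mollified mean square with a weight}

Put $z=T^\theta$. For $\Re s>\frac12$ define
\[
F(s)=\prod_p(1-f(p)p^{-s})^{-1},\qquad M(s)=\sum_n\mu(n)\phi\Big(\frac{\log n}{\log z}\Big)\frac{f(n)}{n^s},\qquad\Delta(s)=F(s)M(s)-1 .
\]
The product converges almost surely and in every $L^m$. Let $M_0(s)$ be the ordinary Dirichlet polynomial obtained from $M(s)$ by putting $f=1$. Let $\Delta_1(s)$ be the conditional expectation of $\Delta(s)$ given the $f(p)$ with $p>y_J$, and put $\Delta_2=\Delta-\Delta_1$.

\begin{lemma}\label{moll}
Let $\frac12+\frac1\ell\le\sigma\le\frac45$ and $|u|\le T^\theta$. Then
\begin{equation}\label{m1}
\|\Delta_1(\sigma+iu)\|_4^2\ll x^{-3(\sigma-1/2)},\qquad\|\Delta_2(\sigma+iu)\|_4^2\ll L^{-1/6}x^{-3(\sigma-1/2)}.
\end{equation}
For every nonnegative short polynomial $\Omega$,
\begin{equation}\label{m2}
\E\big[\Omega(f_\tau)\,|(\zeta M_0)(\sigma+iu+i\tau)-1|^2\big]\le\E\big[\Omega(f)|\Delta(\sigma+iu)|^2\big]+O\big(T^{-1/4}\E\,\Omega(f)\big).
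\end{equation}
\end{lemma}

\begin{proof}
The law of $f$ is invariant under multiplication by $f_u$, so in \eqref{m1} we may take $u=0$. We use the Fourier representation of smooth sieve weights, as in \cite[Appendix D]{gt}. There is a Schwartz function $\chi$ such that $\phi(y)=\int\chi(\xi)e^{-(1+i\xi)y}d\xi$ for $y\ge0$. With $w=(1+i\xi)/\log z$,
\[
F(\sigma)M(\sigma)=\int\chi(\xi)\prod_p(1+I_p)\,d\xi,\qquad I_p=\frac{f(p)p^{-\sigma}(1-p^{-w})}{1-f(p)p^{-\sigma}} .
\]
The $I_p$ are independent and centred, and $|I_p|\ll p^{-\sigma}\min(1,|w|\log p)$. Suppose that $\sigma\ge\frac12+1/\log z$. Splitting the primes at $e^{1/|w|}$ and at $z$, Mertens' estimates give
\[
\sum_p\|I_p\|_\infty^2\ll\log(2+|\xi|),\qquad\sum_{p\le y_J}\|I_p\|_\infty^2\ll|w|^2(\log y_J)^2\ll\frac{1+\xi^2}L .
\]
Since $\E|1+I_p|^8\le1+O(\|I_p\|_\infty^2)$, the product over any set of primes has $L^8$ norm $(2+|\xi|)^{O(1)}$. Therefore $\|\Delta(\sigma)\|_8\ll1$, and the same holds for $\Delta_1$ and $\Delta_2$. Moreover
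\[
\Delta_2(\sigma)=\int\chi(\xi)\Big(\prod_{p\le y_J}(1+I_p)-1\Big)\prod_{p>y_J}(1+I_p)\,d\xi .
\]
The bracket has second moment $\prod_{p\le y_J}(1+\E|I_p|^2)-1$, so $\|\Delta_2(\sigma)\|_2\ll L^{-1/2}$.

The Dirichlet series for $\Delta$ is supported on $n>\sqrt z$. Let $\sigma\ge\frac12+\frac1\ell$ and put $\sigma'=\frac12+\frac12(\sigma-\frac12)$, so that $\sigma'\ge\frac12+1/\log z$. By orthogonality,
\[
\|\Delta(\sigma)\|_2\le z^{-(\sigma-\sigma')/2}\|\Delta(\sigma')\|_2\ll z^{-(\sigma-1/2)/4}.
\]
This bound passes to $\Delta_1$ and $\Delta_2$. Taking a geometric mean gives $\|\Delta_2(\sigma)\|_2\ll L^{-1/4}z^{-(\sigma-1/2)/8}$. Now \eqref{m1} follows from $\|\cdot\|_4\le\|\cdot\|_2^{1/3}\|\cdot\|_8^{2/3}$ and $z\ge x^{36}$.

In \eqref{m2} we may also take $u=0$. Indeed, $\Omega(ff_{-u})$ is again a nonnegative short polynomial. Moving the range of integration by $u$ costs $O(T^{-1/4}\E\Omega(f))$, by \eqref{sup} and the bounds $\zeta\ll T^{1/4}$ and $M_0\ll\sqrt z$.

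Expand the square into three terms. The polynomial $\Omega|M(\sigma)|^2=\sum\omega(a/b)f(a/b)$ has length at most $T^{3\theta}$, and $\sum|\omega|\ll T^{3\theta}\E\Omega(f)$. Apply Theorem \ref{twisted} term by term. The errors add up to $O(T^{-1/4}\E\Omega(f))$. Since $\E[|F(\sigma)|^2f(a/b)]=\zeta(2\sigma)(ab)^{-\sigma}$, the first main terms add up to $\E[\Omega|FM|^2]$.

The second main terms have a nonpositive sum. To see this, note that $\zeta(2-2\sigma)<0$, while
\[
\sum\omega(a/b)(ab)^{\sigma-1}=\E\bigg[\Omega(f)|M(\sigma)|^2\prod_{p\le T}\frac{1-p^{2\sigma-2}}{|1-f(p)p^{\sigma-1}|^2}\bigg]\ge0 .
\]

For the cross term, use $\zeta(\sigma+i\tau)=\sum_{n\le T}n^{-\sigma-i\tau}+O(T^{-1/2})$ \cite[Theorem 4.11]{titch}. Since $|\log(na/b)|\ge1/(2b)$ when $na\ne b$,
\[
\E[\zeta(\sigma+i\tau)f_\tau(a/b)]=\E[F(\sigma)f(a/b)]+O(bT^{-1/2}).
\]
So the cross term equals $-2\Re\E[\Omega FM]$ up to an admissible error. The last term is covered by \eqref{mv}, and \eqref{m2} follows.
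\end{proof}

\subsection{Proof of Proposition \ref{prop}}

For bounded $\lambda$ we may take $X'_\lambda=2$ and $X''_\lambda=0$, by \eqref{mv}. So let $\lambda$ be large, and put $K=\lambda^{1/4}$. If $|\bR|>\lambda$, then $|R(t)|>\lambda/d$ for $t=\tau+h_k$ and some $k$. We claim that one of the following events then occurs, for a suitable constant $C$:
\begin{enumerate}
\item[(a)] $|Q_1(f_t)|>K$ or $|Q_2(f_t)|>K$;
\item[(b)] $\eta(t)<e^{-K}/\ell$, and at most $CK^2$ zeros satisfy $|\gamma-t|\le\delta$;
\item[(c)] $t$ is not regular.
\end{enumerate}
Indeed, if (a) and (c) fail, then Lemma \ref{point} applies with $B\ll K^2$. If (b) also fails, then $\eta(t)\ge e^{-K}/\ell$, so $|R(t)|\ll K^3$. This is impossible for large $\lambda$.

It suffices to construct majorants as in \eqref{dom} for each event and each $k$, and then to add them. Constant majorants are included in $X'_\lambda$.

\emph{Event (a).} Let $Q(f)$ be $Q_1(ff_{h_k})$ or $Q_2(ff_{h_k})$. Applying \eqref{mv} to $\Omega|Q|^{4A}$ gives
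\[
\E[\Omega(f_\tau)\one\{|Q(f_\tau)|>K\}]\le2\lambda^{-A}\,\E[\Omega(f)|Q(f)|^{4A}].
\]
Split $Q=Q'+Q''$, where $Q'$ contains the primes above $y_J$. The squares of the absolute values of the coefficients sum to $O(1)$ for $Q'$ and to $O(1/L)$ for $Q''$. By Hoeffding's inequality, constant multiples of $\lambda^{-A}|Q'|^{4A}$ and $\lambda^{-A}|Q''|^{4A}$ are majorants of the required kind.

\emph{Event (b).} Let $\mathcal B$ be the set of $y\in[T,2T]$ such that (b) holds at $t=y+h_k$. Consider an interval of length $1/\ell$ that contains a point $y_0\in\mathcal B$. Every point $y$ of $\mathcal B$ in this interval has $y+h_k$ within $e^{-K}/\ell$ of an ordinate, and that ordinate is within $2/\ell\le\delta$ of $y_0+h_k$. So $\mathcal B$ occupies a proportion $O(K^2e^{-K})$ of each such interval.

The frequencies of $y\mapsto\Omega(f_y)$ are $O(\ell)$. Hence $\Omega(f_y)=\int\Omega(f_w)\,\ell\,\varphi(\ell(y-w))\,dw$ for a fixed Schwartz function $\varphi$. It follows that
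\[
\int_{\mathcal B}\Omega(f_y)\,dy\ll K^2e^{-K}\int\frac{\Omega(f_w)\,dw}{(1+\dist(w,[T,2T]))^2}\ll K^2e^{-K}\,T\,\E\,\Omega(f),
\]
where we used \eqref{mv} on consecutive intervals of length $T$. The majorant is a constant of size $O(K^2e^{-K})=O(\lambda^{-A})$.

\emph{Event (c).} There are $O(T^{4/5})$ zeros with $\beta>\frac34$ and $|\gamma|\le4T$ \cite[Theorem 9.17]{titch}. Each of them makes $t$ irregular on a set of measure $O(x)$. By \eqref{sup}, these zeros contribute $O(T^{-1/10}\E\Omega(f))$.

Suppose instead that the offending zero $\rho$ has $\beta\le\frac34$. Put $n=\lfloor(\beta-\frac12)\ell\rfloor$, so that $K/2-1<n\le\ell/4$. The disc of radius $1/\ell$ about $\rho$ lies in $it+\mathcal R_n$, where
\[
\mathcal R_n=\Big\{\sigma+iu:\ \frac{n-1}\ell\le\sigma-\frac12\le\frac{n+2}\ell,\quad|u|\le\frac{e^{2n+3}}\ell\Big\}.
\]
The function $|\zeta M_0-1|^2$ is subharmonic on the disc and equals $1$ at $\rho$. So the indicator of this case is at most
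\[
\sum_{K/2-1<n\le\ell/4}\ell^2\iint_{\mathcal R_n}|(\zeta M_0)(\sigma+iu+it)-1|^2\,d\sigma\,du .
\]
Multiply by $\Omega(f_\tau)$, take expectations and apply \eqref{m2}. Since $\ell^2\operatorname{area}(\mathcal R_n)\ll e^{2n}$, the error terms add up to $O(x^{1/2}T^{-1/4}\E\Omega(f))$. The main terms are at most $\E[\Omega(f)(X_1+X_2)]$, where
\[
X_m=2\sum_{K/2-1<n\le\ell/4}\ell^2\iint_{\mathcal R_n}|\Delta_m(\sigma+iu+ih_k)|^2\,d\sigma\,du,\qquad m=1,2.
\]
The function $X_1$ depends only on the primes above $y_J$. By \eqref{m1} and Minkowski's inequality,
\[
\|X_1\|_2\ll\sum_{n>K/2-1}e^{2n}e^{-3n}\ll e^{-K/2},\qquad\|X_2\|_2\ll L^{-1/6}e^{-K/2}.
\]
Both $e^{-K/2}$ and $T^{-1/10}$ are $O(\lambda^{-A})$ for $\lambda\le L^2$. This proves \eqref{dom}.

It remains to bound $\|\bR\|_q$. Taking $\Omega=1$ in \eqref{dom} gives $\PP(|\bR|>\lambda)\ll\lambda^{-A}$ for $\lambda\le L^2$. Hence $\E\min(|\bR|,L^2)^q\ll1$. By \cite[Theorem 9.6(B)]{titch},
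\[
|\log\zeta(\tfrac12+it)|\ll L+\sum_{|\gamma-t|\le1}\big|\log|t-\gamma|\big|,
\]
and each unit interval contains $O(L)$ ordinates. So $\|\bY\|_{2q}\ll L$. Also $\|\bS(f_\tau)\|_{2q}\ll v$, by \eqref{mv} applied to $|\bS|^A$. The Cauchy--Schwarz inequality now gives
\[
\E\big[|\bR|^q\one\{|\bR|>L^2\}\big]\ll L^{q}L^{-A}\ll1 .
\]
This completes the proof. \hfill$\Box$

\end{document}
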